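\documentclass[aps,prl,reprint,amsmath,amssymb]{revtex4-2}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\thetheorem}{S\arabic{theorem}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{An Exact Line of Non-Gaussian Critical States in Inverse-Square Height Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a one-parameter family of integer-valued chains with couplings
$J_n\sim n^{-2}$ at the marginal point, where the energy of a step
balances its entropy. The family contains the self-dual chain of Kjaer
and Hilhorst. Its mobility takes any prescribed value $\mu\in(0,1)$, and
its scaling limit is a M\"obius-invariant, non-Gaussian field with
characteristic functional $\det(1-\mu K_F)$. Every chain with the same
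exact tail lies between two members of the family, whatever its finite
core or cosine potential. So does a Josephson junction shunted by the
resistance quantum. At every Josephson energy and capacitance, its phase
neither localizes nor diffuses freely.
\end{abstract}
\maketitle

At the transition of the inverse-square Ising ferromagnet, the
logarithmic energy of a domain wall matches its entropy. This is the
content of the jump relation $2\beta_cBm_c^2=1$~\cite{Jump}. The walls
still become rare at large scales, and correlations approach their
plateau logarithmically~\cite{Profile}. Ising walls must alternate in
sign. For an integer-valued height they need not, and the same balance
occurs at $\beta B=1$. What is the critical state of such a chain?

The same question arises for a resistively shunted Josephson junction
at the Schmid--Bulgadaev point~\cite{Schmid,Bulgadaev}. Continuum field
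theory predicts that walls survive on all scales, producing a line of
conformally invariant states with continuously varying
mobility~\cite{GHM,KF,CKLM,PT}. The critical behavior of the microscopic
junction is still debated~\cite{Murani,Masuki,Daviet,Paris,Capone,PBM}.
For the chains, there are rigorous results at low~\cite{FZ} and high
temperature~\cite{Garban,CDL}. At the marginal point, Kjaer and Hilhorst
found the covariance of one special chain by duality~\cite{KH}. We
determine the entire limit law of that chain and of a line of chains
through it. We then use the line to bound the others.

\emph{Three critical models.---}
Place heights $h_j$ on the ring $\Z/N\Z$, and identify configurations
that differ by a common integer. With $\xi_k=2\pi k/N$ and
$\hat h_k=N^{-1}\sum_jh_je^{-i\xi_kj}$, the energy is
\begin{equation}\label{energy}
 H_a(h)=\tfrac12\langle h,Ah\rangle=\frac N2\sum_ka(\xi_k)|\hat h_k|^2 .
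\end{equation}
The inverse temperature is absorbed in the symbol $a$. The energy
$\sum_j\sum_{n\ge1}J_n(h_{j+n}-h_j)^2$ has
$a(\xi)=4\sum_nJ_n(1-\cos n\xi)$. Call a symbol \emph{critical} if it is
even, $2\pi$-periodic, continuous, positive off $2\pi\Z$, and
\begin{equation}\label{critical}
 a(\xi)=2\pi|\xi|+O(\xi^2).
\end{equation}
This includes $J_n=n^{-2}$ beyond any finite nonnegative core.

The \emph{integer chain} has $h_j\in\Z$ and weight $e^{-H_a}$. The
\emph{cosine chain} has $h_j\in\R$ and weight
$\exp(-H_a+E_J\sum_j\cos2\pi h_j)$, with $E_J>0$. The \emph{junction}
is a real field on $\R/N\Z$, with Fourier coefficients $\tilde h_k$ and
action
\begin{equation}\label{junction}
 \frac N2\sum_{k\in\Z}(2\pi|\xi_k|+m\xi_k^2)|\tilde h_k|^2
 -E_J\int_0^N\cos2\pi h(t)\,dt .
\end{equation}
The quadratic part defines a Gaussian field whose mean is uniform
modulo one. Equation~\eqref{junction} is the Caldeira--Leggett
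action~\cite{CL} for the phase $2\pi h$, with shunt resistance
$\pi\hbar/2e^2$ and inverse temperature $N$. The constant $m>0$ is
proportional to the capacitance. For the junction we put $h_j=h(j)$.

We study the mobility and the smeared increments,
\begin{align}
 \mu_N(\xi_k)&=2\pi|\xi_k|\,N\,\E|\hat h_k|^2,\qquad 0<|\xi_k|\le\pi,\\
 X_N(F)&=\sum_jF(2\pi j/N)\,(h_{j+1}-h_j).
\end{align}
Here $F=\sum_kF_ke^{ik\theta}$ is a smooth real function on the circle.
Without the integer constraint or the cosine, $\mu_N(\xi)=1+O(|\xi|)$
and $X_N(F)$ is Gaussian. In a localized state the mobility vanishes at
low frequency.

\emph{A solvable critical line.---}
Let $f_s(x)={}_2F_1(s,1-s;1;x)$. For $0<\mu<1$ and
$s=\xi/2\pi\in[0,1]$, put
\begin{equation}\label{family}
 a_\mu(\xi)=4\pi\sin(\pi s)\,\frac{f_s(1-\mu)}{f_s(\mu)} .
\end{equation}
This symbol is critical, and its couplings are nonnegative, with
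$J_n=n^{-2}+O(n^{-4})$. The value $\mu=1/2$ gives
$J_n=1/(n^2-1/4)$, the chain of Ref.~\cite{KH}. For the integer chain
with symbol $a_\mu$ we prove, uniformly in $N$,
\begin{equation}\label{mobility}
 \mu_N(\xi)=\mu+O(|\xi|).
\end{equation}
Let $P_+$ and $P_-$ project onto the nonnegative and negative Fourier
modes on the circle, and set
\begin{equation}\label{KF}
 K_F=P_-\,e^{-iF}P_+\,e^{iF}P_- .
\end{equation}
This operator is nonnegative and trace class. The scaling limit is
\begin{equation}\label{limit}
 \boxed{\ \lim_{N\to\infty}\E\,e^{iX_N(F)}=\det(1-\mu K_F).\ }
\end{equation}

The limit is M\"obius invariant. Indeed, for an automorphism $\psi$ of
the disc, the unitary map $f\mapsto\sqrt{\psi'}\,f\circ\psi$ commutes
with $P_\pm$ and carries $K_F$ to $K_{F\circ\psi}$. To see that the limit
is not Gaussian, take $F_x(\theta)=2\arg(1-xe^{-i\theta})$ with $|x|<1$.
Up to sign, $X_N(F_x)/2\pi$ is asymptotically the difference between the
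harmonic averages of the height at $x$ and at $0$. We find
\begin{equation}\label{twopoint}
 \det(1-\mu K_{F_x})=1-\mu|x|^2 .
\end{equation}
The variance of this difference diverges as $|x|\to1$, while
Eq.~\eqref{twopoint} stays above $1-\mu$. The chain is rough, but its
coarse-grained height has long-range order modulo one.

\emph{Arbitrary cores and the junction.---}
Fix any of the three models, with any critical symbol and any
$E_J,m>0$. There are $0<\mu_-\le\mu_+<1$ and $C<\infty$ such that, for
all $N$,
\begin{equation}\label{bounds}
 \mu_--C|\xi|\le\mu_N(\xi)\le\mu_++C|\xi| .
\end{equation}
Moreover, every subsequential limit $\Phi(F)$ of $\E e^{iX_N(F)}$
satisfies
\begin{equation}\label{sandwich}
 \det(1-\mu_+K_F)\le\Phi(F)\le\det(1-\mu_-K_F).
\end{equation}
No such limit is Gaussian. Summing Eq.~\eqref{bounds} over frequencies
gives, for $1\le r\le N/2$,
\begin{equation}\label{rough}
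 \frac{\mu_-}{\pi^2}\log r-C\le\E(h_r-h_0)^2\le\frac{\mu_+}{\pi^2}\log r+C .
\end{equation}
Thus an arbitrarily strong Josephson coupling fails to localize the
critical junction, and an arbitrarily weak one lowers its mobility at
all small frequencies (Table~\ref{tab}).

For integer chains the constants are explicit. If $1/a$ is uniformly
within a small $\varepsilon$ of $1/a_\mu$, we may take
$\mu_\pm=\mu+O(\varepsilon)$. A perturbation of the core therefore
cannot grow with scale, even logarithmically. For the pure chain
$J_n=n^{-2}$ we may take $\mu_-=0.70$ and $\mu_+=0.81$. If its
nearest-neighbor coupling $J_1$ is made large, both $\log(1/\mu_-)$ and
$\log(1/\mu_+)$ are of order $J_1$. The critical mobility depends on the
core.

\begin{table*}[t]
\caption{Large-scale observables at the marginal point. In the last
column the bounds hold for every limit point.}
\label{tab}
\begin{ruledtabular}
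\begin{tabular}{lccc}
 & Real Gaussian chain & Integer chain $a_\mu$ & Any of the three models\\
\hline
Mobility & $1$ & $\mu$ & in $[\mu_-,\mu_+]\subset(0,1)$\\
$\E e^{iX_N(F_x)}$ & $1-|x|^2$ & $1-\mu|x|^2$ & in $[1-\mu_+|x|^2,\,1-\mu_-|x|^2]$
\end{tabular}
\end{ruledtabular}
\end{table*}

\emph{Origin of the solution.---}
Take a harmonic function in the disc that equals $h_j$ on the $j$th of
$N$ equal arcs and is reflecting on the gaps between them. Its Dirichlet
integral, multiplied by $\pi$, is $H_{a_\mu}(h)$. If the arcs cover a
fraction $\lambda$ of the circle, then $\mu=\cos^2(\pi\lambda/2)$. The
sum over integer heights is the theta function of a hyperelliptic curve
branched at the ends of the arcs. Fay's identity turns it into a
determinant of explicit Szeg\H o kernels. As $N\to\infty$, the kernel
between the inside and the outside of the disc becomes $\sqrt\mu$ times
the Cauchy kernel. This gives Eq.~\eqref{limit}.

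The fermionic nature of theta functions is
classical~\cite{Fay,AGMV,Zam}, and such lattice sums also describe
filling fractions in matrix models~\cite{BDE}. Determinants like
Eq.~\eqref{limit} occur in electron counting statistics~\cite{LLL}.
Gaudin's lattice gas is solvable at the same coupling~\cite{Gaudin}, but
it restricts the charge at each site. The chains \eqref{family} are
instead Gaussian measures on a full lattice. They obey Ginibre's
inequalities, and they range far enough in both directions to enclose
every critical symbol.

For a general core we do not prove that the mobility has a limit, or
that the two bounds in Eq.~\eqref{sandwich} can be made to coincide.
That remains open. Tails that violate Eq.~\eqref{critical}, such as
logarithmically corrected ones, are also not covered.

\paragraph*{Data and code availability.}
No data or code are needed. All proofs follow below.

\clearpage
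\onecolumngrid
\section*{End Matter}
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}

\paragraph*{A. Classical identities for theta functions.}
Consider a compact Riemann surface of genus $g$ with canonical cycles
$\mathcal A_i,\mathcal B_i$. Let $v=(v_1,\dots,v_g)$ be the holomorphic
differentials with $\oint_{\mathcal A_i}v_j=\delta_{ij}$, and put
\[
 \tau_{ij}=\oint_{\mathcal B_i}v_j,\qquad
 \Theta(\zeta)=\sum_{n\in\Z^g}e^{i\pi n\cdot\tau n+2\pi i\,n\cdot\zeta}.
\]
The matrix $\operatorname{Im}\tau$ is positive definite. Assume
$\Theta(0)\ne0$. The prime form $\mathsf E(p,q)$ is antisymmetric,
vanishes only on the diagonal, and equals $p-q+O((p-q)^3)$ in a local
coordinate. The bidifferential $\mathsf B=d_pd_q\log\mathsf E$ has zero
$\mathcal A$ periods, and its only singularity is a double pole without
residue on the diagonal. The Szeg\H o kernel is
$S(p,q)=\Theta(\int_q^pv)/[\Theta(0)\mathsf E(p,q)]$.
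Corollaries 2.12 and 2.19 of Ref.~\cite{Fay} state that
\begin{gather}
 S(p,q)^2=\mathsf B(p,q)+\sum_{i,j}\partial_i\partial_j\log\Theta(0)\,v_i(p)v_j(q),
 \label{fay2}\\
 \frac{\Theta\bigl(\sum_i\int_{q_i}^{p_i}v\bigr)}{\Theta(0)}\,
 \frac{\prod_{i<j}\mathsf E(p_i,p_j)\mathsf E(q_j,q_i)}{\prod_{i,j}\mathsf E(p_i,q_j)}
 =\det\bigl[S(p_i,q_j)\bigr].
 \label{fayn}
\end{gather}

Now let the surface be hyperelliptic, with branch points
$e_1,\dots,e_{2g+2}$ in this order on a circle. Suppose the $\mathcal B$
cycles generate the same lattice as the loops around the arcs
$[e_{2j-1},e_{2j}]$. Suppose the $\mathcal A$ cycles generate the same
lattice as the loops around the complementary arcs. The zero theta
characteristic then corresponds to the partition of the branch points
by parity of index~\cite[Ch.~IIIa]{Mumford}. Its Szeg\H o kernel
is~\cite[Chs.~I--II]{Fay}
\begin{equation}\label{szego}
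 S(z,w)=\frac12\left[\frac{\gamma(z)}{\gamma(w)}+\frac{\gamma(w)}{\gamma(z)}\right]
 \frac{\sqrt{dz\,dw}}{z-w},\qquad
 \gamma(z)^4\propto\prod_j\frac{z-e_{2j}}{z-e_{2j-1}} .
\end{equation}
Changing the lift of one point to the universal cover changes this
kernel at most by a sign.

\paragraph*{B. Ginibre monotonicity.}
A vector is \emph{neutral} if its entries sum to zero. Let $X$ be a
centered Gaussian vector plus a common uniform shift modulo one.
Reweight its law by $\exp(\sum_i\epsilon_i\cos2\pi X_i)$, with
$\epsilon_i\ge0$. For neutral $g$, the expectation
$\E\cos2\pi\langle g,X\rangle$ is nondecreasing in each $\epsilon_i$. It
is nonincreasing in the Gaussian covariance, viewed as a form on neutral
vectors~\cite{Ginibre,FP,RSD}.

We recall the argument. Take two copies of a density proportional to
$\exp(-H(X)+\sum_i\epsilon_i\cos2\pi X_i)$, with $H$ quadratic, and put
$u=X+X'$ and $v=X-X'$. The joint weight is
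\[
 e^{-H(u)/2}\,e^{-H(v)/2}\exp\Bigl(2\sum_i\epsilon_i\cos\pi u_i\cos\pi v_i\Bigr),
\]
a positive mixture of products $\phi(u)\phi(v)$. Let $O=\ell^2$ or
$O=-\cos\ell$, with $\ell$ linear. Then $O(X)-O(X')$ is also a product
of this form. Any two such observables are therefore nonnegatively
correlated, which gives the signs of the required derivatives.
Degenerate covariances and the uniform shift are limits of this
setting. So are integer constraints, obtained as $\epsilon_i\to\infty$.

\clearpage
\begin{center}
{\Large\bfseries Supplemental Material}
\end{center}
\setcounter{equation}{0}
\setcounter{secnumdepth}{1}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thesection}{S\arabic{section}}

Sections~S1--S3 concern the integer chain with symbol $a_\mu$.
Sections~S4--S5 treat general models. Constants may depend on the model,
but not on $N$.

\section{Exact representation by a theta function}

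Write $\mu=\cos^2(\vartheta/2)$ with $0<\vartheta<\pi$, and let $N\ge2$.
Parametrize the unit circle by $z=e^{i(2\pi j+t)/N}$. The arc $I_j$ is
given by $|t|\le\vartheta$. The gap $G_j$ is given by
$\vartheta\le t\le2\pi-\vartheta$ and joins $I_j$ to $I_{j+1}$. The curve
\[
 Y^2=z^{2N}-2z^N\cos\vartheta+1
\]
has genus $N-1$ and is branched at the ends of the arcs. Its first sheet
is the complement of the arcs, with $Y(0)=1$. There $Y>0$ on the rays
$z^N<0$, so $Y\sim-z^N$ at infinity. On the inner side of $I_j$ and on
$G_j$, respectively,
\begin{equation}\label{Ybdry}
 Y=e^{it/2}\sqrt{2\cos t-2\cos\vartheta},\qquad
 Y=e^{i(t-\pi)/2}\sqrt{2\cos\vartheta-2\cos t}.
\end{equation}
To each $h\in\R^N$ associate the holomorphic differential
\begin{equation}\label{vh}
 v_h=\sum_{k=1}^{N-1}c_k\,\frac{z^{k-1}dz}{Y},\qquad
 c_k=\frac{N\sin\pi s}{\pi f_s(\mu)}\,\hat h_k,\qquad s=\frac kN .
\end{equation}
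Since $f_s=f_{1-s}$, we have $c_{N-k}=\overline{c_k}$.

\begin{lemma}[Periods]\label{periods}
Let $A$ have symbol $a_\mu$. Integrating counterclockwise along the
inner side of the circle,
\[
 2\int_{G_j}v_h=h_{j+1}-h_j,\qquad 2\int_{I_j}v_h=\frac{i}{2\pi}(Ah)_j .
\]
\end{lemma}
\begin{proof}
The Mehler--Dirichlet formula reads
\begin{equation}\label{mehler}
 \int_{-\chi}^{\chi}\frac{e^{i(s-1/2)t}\,dt}{\sqrt{2\cos t-2\cos\chi}}
 =\pi f_s\bigl(\sin^2(\chi/2)\bigr),\qquad 0<\chi<\pi .
\end{equation}
On the circle, $z^{k-1}dz=(i/N)e^{i\xi_kj}e^{ist}dt$. Use
Eq.~\eqref{Ybdry}, with $\chi=\vartheta$ on the arc. On the gap,
substitute $t\to t+\pi$ and take $\chi=\pi-\vartheta$. This gives
\[
 \int_{I_j}\frac{z^{k-1}dz}{Y}=\frac{i\pi}{N}f_s(1-\mu)\,e^{i\xi_kj},\qquad
 \int_{G_j}\frac{z^{k-1}dz}{Y}=\frac{i\pi}{N}f_s(\mu)\,e^{i\xi_k(j+1/2)} .
\]
Multiply by $2c_k$ and sum, using
$2i\sin(\pi s)e^{i\xi_k/2}=e^{i\xi_k}-1$ for the gap.
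\end{proof}

\begin{proposition}[Couplings]
The symbol $a_\mu$ is critical. Its couplings satisfy $J_n\ge0$ and
$J_n=n^{-2}+O(n^{-4})$.
\end{proposition}
\begin{proof}
The function $f_s(x)$ is smooth in $s\in[0,1]$, is at least one, and
equals one at $s=0$. Thus $a_\mu$ is smooth on $[0,2\pi]$ and symmetric
about $\pi$, with $a_\mu(0)=0$ and $a_\mu'(0)=2\pi$. Integrating
$J_n=-(4\pi)^{-1}\int_0^{2\pi}a_\mu\cos n\xi\,d\xi$ by parts gives the
asymptotics.

Pairing $k$ with $N-k$ shows that $v_h$ is imaginary along the arcs and
real along the gaps. By Lemma~\ref{periods}, the harmonic function
$u=2\operatorname{Re}\int v_h$ in the disc can be normalized to equal
$h_j$ on every $I_j$. It has zero normal derivative on the gaps and
outward flux $(Ah)_j/2\pi$ through $I_j$. Take $h$ to be the indicator
of site $0$. Reflection across the gaps and the maximum principle give
$u\ge0$. The flux through every other arc is then nonpositive. Hence
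$\sum_{n\equiv j\bmod N}J_{|n|}\ge0$ for $j\not\equiv0$. Let
$N\to\infty$.
\end{proof}

Let $\mathcal G_j$ be the closed cycle that follows $G_j$ on the first
sheet and returns on the second. For $1\le j\le N-1$, put
$\mathcal A_j=\mathcal G_0+\dots+\mathcal G_{j-1}$, and let
$\mathcal B_j$ encircle $I_j$ on the first sheet. With suitable
orientations of the $\mathcal B_j$, this is a canonical basis of the
kind required for Eq.~\eqref{szego}. The $\mathcal G_j$ are disjoint,
and their sum is homologous to zero.

\begin{proposition}[Theta representation]\label{theta}
In this basis $\Theta(0)>0$, and for every chain $\Gamma$ on the curve,
\begin{equation}\label{thetarep}
 \frac{\Theta(\int_\Gamma v)}{\Theta(0)}=\E\exp\Bigl(2\pi i\int_\Gamma v_h\Bigr).
\end{equation}
Consequently,
\begin{equation}\label{SB}
 S(z,w)^2=\mathsf B(z,w)-4\pi^2\,\E[v_h(z)v_h(w)].
\end{equation}
\end{proposition}
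\begin{proof}
Represent each configuration with $h_0=0$. Lemma~\ref{periods} gives
$\oint_{\mathcal A_j}v_h=h_j$, so $v_h=\sum_jh_jv_j$. It also gives
$\oint_{\mathcal B_j}v_h=(i/2\pi)(Ah)_j$, with the sign fixed by
$\operatorname{Im}\tau>0$. Thus $e^{i\pi h\cdot\tau h}=e^{-H_{a_\mu}(h)}$,
which proves Eq.~\eqref{thetarep}. It follows that
$\partial_i\partial_j\log\Theta(0)=-4\pi^2\E[h_ih_j]$. Insert this in
Eq.~\eqref{fay2}.
\end{proof}

In Eq.~\eqref{szego} we may take
\begin{equation}\label{gamma}
 \gamma(z)=\left(\frac{1-e^{-i\vartheta}z^N}{1-e^{i\vartheta}z^N}\right)^{1/4},
 \qquad\gamma(0)=1 .
\end{equation}
This function is single valued on the first sheet, because each arc
contains one zero and one pole of $\gamma^4$. Its square
$(1-e^{-i\vartheta}z^N)/Y$ changes sign between the sheets. Following a
ray $z^N<0$ gives $\gamma(\infty)=e^{-i\vartheta/2}$. As $N\to\infty$,
we therefore have, locally uniformly,
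\begin{equation}\label{gammalim}
 \gamma\to1\quad(|z|<1),\qquad\gamma\to e^{-i\vartheta/2}\quad(|z|>1).
\end{equation}

\section{The exact covariance}

Put $d_j=h_{j+1}-h_j$.

\begin{theorem}[Increment correlations]\label{covariance}
There is a symmetric random variable $W$, independent of $N$ and with
$|W|\le1-\vartheta/\pi$, such that
\begin{equation}\label{dd}
 \E[d_0d_r]=-\frac{\mu}{2\pi^2}\sum_{n\equiv r\bmod N}\E\,\frac1{(n+W)^2},
 \qquad r\not\equiv0 .
\end{equation}
In particular, Eq.~\eqref{mobility} holds.
\end{theorem}
\begin{proof}
Integrate Eq.~\eqref{SB} over the disjoint cycles $\mathcal G_r$ and
$\mathcal G_0$. The term $\mathsf B$ contributes zero, and the last term
gives $-4\pi^2\E[d_rd_0]$. By Eq.~\eqref{szego},
\[
 S(z,w)^2=\left[2+\frac{\gamma(z)^2}{\gamma(w)^2}+\frac{\gamma(w)^2}{\gamma(z)^2}\right]
 \frac{dz\,dw}{4(z-w)^2}.
\]
The constant term cancels between the two sheets. The other terms are
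odd under the exchange of sheets in each variable, so each cycle
contributes twice its gap.

On a gap, $\gamma^2=e^{-i\vartheta/2}\rho(t)$, where
\[
 \rho(t)=\frac{2\sin\frac{t-\vartheta}2}{\sqrt{2\cos\vartheta-2\cos t}}>0,
 \qquad\rho(2\pi-t)=\frac1{\rho(t)} .
\]
For $z=e^{i(2\pi r+t)/N}$ and $w=e^{it'/N}$, the partial fraction
expansion of $\sin^{-2}$ gives
\[
 \frac{dz\,dw}{(z-w)^2}=\sum_{n\equiv r\bmod N}\frac{dt\,dt'}{(2\pi n+t-t')^2}.
\]
Therefore
\begin{equation}\label{ddint}
 -4\pi^2\E[d_0d_r]=\sum_{n\equiv r\bmod N}
 \int_\vartheta^{2\pi-\vartheta}\!\!\int_\vartheta^{2\pi-\vartheta}
 \left[\frac{\rho(t)}{\rho(t')}+\frac{\rho(t')}{\rho(t)}\right]
 \frac{dt\,dt'}{(2\pi n+t-t')^2}.
\end{equation}
The part of the numerator of $\rho$ that is even about $t=\pi$ equals
$2\cos(\vartheta/2)\cos((t-\pi)/2)$. Equation~\eqref{mehler} with $s=0$
then gives $\int\rho\,dt=\int\rho^{-1}dt=2\pi\sqrt\mu$. The bracket in
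Eq.~\eqref{ddint} thus has total mass $8\pi^2\mu$. Normalize it to a
probability density and put $W=(t-t')/2\pi$. This proves Eq.~\eqref{dd}.

Since $\sum_rd_r=0$, Fourier transformation at $\xi=\xi_k$ yields
\[
 4\sin^2(\xi/2)\,N\,\E|\hat h_k|^2
 =\frac{\mu}{2\pi^2}\sum_{n\ne0}(1-\cos n\xi)\,\E\frac1{(n+W)^2}.
\]
By symmetry, $\E(n+W)^{-2}=n^{-2}+O(n^{-4})$. Also
$\sum_{n\ne0}(1-\cos n\xi)n^{-2}=\pi|\xi|-\xi^2/2$ for $|\xi|\le\pi$.
The right side is therefore $\mu|\xi|/2\pi+O(\xi^2)$, which is
Eq.~\eqref{mobility}.
\end{proof}

By translation invariance, distinct Fourier modes are uncorrelated.
Theorem~\ref{covariance} gives
\begin{equation}\label{modes}
 \E|\hat h_k|^2\le\frac C{|k|}\quad(0<|k|\le N/2),\qquad
 \lim_{N\to\infty}\E|\hat h_k|^2=\frac{\mu}{4\pi^2|k|}.
\end{equation}
Expanding $X_N(F)$ in discrete Fourier modes, we obtain for smooth $F$
\begin{equation}\label{equi}
 \E X_N(F)^2\le C\|F\|_{C^1}^2,\qquad
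 X_N(F)-2\pi\sum_{0<|k|<N/2}ikF_{-k}\hat h_k\longrightarrow0\quad\hbox{in }L^2 .
\end{equation}

\section{The scaling limit}

Write $z^*=1/\bar z$ and $U_N(z)=\sum_{1\le k<N/2}\hat h_kz^k$. The
\emph{sides} are the regions $|z|<1$ and $|z|>1$ of the first sheet.
Define $\widetilde{\mathsf B}(z,w)=\mathsf B(z,w)-dz\,dw/(z-w)^2$ if
$z,w$ are on the same side, and $\widetilde{\mathsf B}=\mathsf B$
otherwise.

\begin{lemma}[Limits away from the circle]\label{inside}
In mean square, uniformly on compact sets, $v_h-dU_N(z)\to0$ inside the
circle and $v_h-d\,\overline{U_N(z^*)}\to0$ outside. Moreover
$\widetilde{\mathsf B}\to0$ locally uniformly.
\end{lemma}
\begin{proof}
By Eqs.~\eqref{vh} and \eqref{modes}, $\E|c_k|^2\le C\min(k,N-k)$. For
fixed $k$, the factor multiplying $\hat h_k$ in $c_k$ tends to $k$.
Inside the circle $Y\to1$, which gives the first limit. Outside,
$-Y/z^N\to1$. Writing $k=N-l$, the corresponding term of $v_h$ is
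asymptotic to $-l\,\overline{\hat h_l}\,z^{-l-1}dz$. This gives the
second limit.

Now use Eq.~\eqref{SB}. For points on the same side,
$\E[v_h(z)v_h(w)]\to0$, since $\E[\hat h_k\hat h_l]=0$ for
$1\le k,l<N/2$. Also
\[
 S(z,w)^2-\frac{dz\,dw}{(z-w)^2}
 =\left[\frac{\gamma(z)}{\gamma(w)}-\frac{\gamma(w)}{\gamma(z)}\right]^2
 \frac{dz\,dw}{4(z-w)^2}\longrightarrow0
\]
by Eq.~\eqref{gammalim} and Cauchy's estimate. For $|z|<1<|w|$, the same
equation gives $S^2\to\mu\,dz\,dw/(z-w)^2$. By Eq.~\eqref{modes},
\[
 4\pi^2\E[v_h(z)v_h(w)]\longrightarrow-\mu\sum_{k\ge1}kz^{k-1}w^{-k-1}dz\,dw
 =-\frac{\mu\,dz\,dw}{(z-w)^2}.
\]
The two contributions to $\mathsf B$ cancel.
\end{proof}

\begin{theorem}[Characteristic functional]\label{scaling}
Equation~\eqref{limit} holds for every smooth real $F$.
\end{theorem}
\begin{proof}
\emph{Rational symbols.}
Take distinct nonzero points $x_1,\dots,x_n,y_1,\dots,y_n$ in the disc,
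and put
\[
 R(z)=\prod_i\frac{z-x_i}{z-y_i},\qquad R^*(z)=\overline{R(z^*)},\qquad
 F=2\operatorname{Im}\log R\quad\hbox{on the circle}.
\]
The logarithm is the branch in $|z|\ge1$ that vanishes at infinity.
Then $e^{iF}=R/R^*$ and $F_{-k}=(i/k)\sum_i(x_i^k-y_i^k)$ for $k\ge1$.
Let $\Gamma$ consist of paths from $y_i$ to $x_i$ in the punctured disc,
together with their reflections from $y_i^*$ to $x_i^*$.
Lemma~\ref{inside} and Eq.~\eqref{equi} give
$2\pi\int_\Gamma v_h+X_N(F)\to0$ in $L^2$. Moreover $\int_\Gamma v_h$ is
real: the relation $c_{N-k}=\overline{c_k}$ makes the integrals over a
path and its reflection complex conjugates. The law of $h$ is symmetric,
so Proposition~\ref{theta} gives
\begin{equation}\label{step1}
 \E e^{iX_N(F)}=\Theta\Bigl(\int_\Gamma v\Bigr)\Big/\Theta(0)+o(1).
\end{equation}

\emph{Fay's identity.}
Apply Eq.~\eqref{fayn} with $p=(x,x^*)$ and $q=(y,y^*)$, using one lift
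of each side and the coordinate $z$. Write $C_{xy}$ for the Cauchy
matrix $[(x_i-y_j)^{-1}]$, and similarly for the other point sets. The
product of prime forms equals
\begin{equation}\label{prime}
 \det C_{xy}\,\det C_{x^*y^*}\,
 \exp\Bigl(\frac12\int_\Gamma\int_\Gamma\widetilde{\mathsf B}\Bigr).
\end{equation}
To verify this, let $\ell(z,w)=\log[\mathsf E(z,w)/(z-w)]$ on the same
side, so that $\ell(z,z)=0$. On opposite sides let $\ell$ be
$\log\mathsf E$ with the inner point written first. Then $\ell$ is
symmetric and $d_zd_w\ell=\widetilde{\mathsf B}$. Give the points of $p$
the sign $\epsilon=1$ and those of $q$ the sign $\epsilon=-1$. By
Cauchy's determinant formula, the product of prime forms divided by the
two determinants is
$\pm\exp\frac12\sum_{\alpha,\beta}\epsilon_\alpha\epsilon_\beta\ell(z_\alpha,z_\beta)$.
The signs sum to zero on each side, so this double sum is
$\int_\Gamma\int_\Gamma\widetilde{\mathsf B}$. Letting $x_i\to y_i$
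shows that the overall sign is positive.

The exponential in Eq.~\eqref{prime} tends to one by Lemma~\ref{inside}.
By Eqs.~\eqref{szego} and \eqref{gammalim}, the matrix on the right of
Eq.~\eqref{fayn} tends to
\[
 \begin{pmatrix}C_{xy}&\sqrt\mu\,C_{xy^*}\\ \sqrt\mu\,C_{x^*y}&C_{x^*y^*}\end{pmatrix}.
\]
The choice of lifts can multiply both off-diagonal blocks by $-1$, which
does not affect the determinant. Taking the Schur complement in
Eq.~\eqref{step1} gives
\begin{equation}\label{finite}
 \lim_{N\to\infty}\E e^{iX_N(F)}=\det(1-\mu M),\qquad
 M=C_{xy}^{-1}C_{xy^*}C_{x^*y^*}^{-1}C_{x^*y}.
\end{equation}

\emph{Identification of the operator.}
Let $\mathcal H_\pm$ be the ranges of $P_\pm$. Let
$V\subset\mathcal H_-$ be spanned by the functions $(z-y_j)^{-1}$, and
$V^*\subset\mathcal H_+$ by the functions $(z-y_j^*)^{-1}$.

For $f\in\mathcal H_+$, the function $P_-(f/R)$ is the sum of the
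principal parts of $f/R$ at the $x_i$. Hence $\Pi_-f=R\,P_-(f/R)$
belongs to $V$. The difference $f-\Pi_-f=R\,P_+(f/R)$ vanishes at every
$x_i$. Thus $\Pi_-$ is interpolation at the $x_i$, and its matrix from
$V^*$ to $V$ is $C_{xy}^{-1}C_{xy^*}$. In the same way,
$\Pi_+f=R^*P_+(f/R^*)$ maps $\mathcal H_-$ into $V^*$ and interpolates
at the $x_i^*$. Its matrix from $V$ to $V^*$ is
$C_{x^*y^*}^{-1}C_{x^*y}$.

The operator $\Pi_-\Pi_+$ on $\mathcal H_-$ therefore has range in $V$,
where its matrix is $M$. Multiplication by $R$ is invertible on
$\mathcal H_-$, and on that space
\[
 R^{-1}\Pi_-\Pi_+R=P_-\frac{R^*}{R}P_+\frac{R}{R^*}=K_F .
\]
Hence $\det(1-\mu M)=\det(1-\mu K_F)$.

\emph{General test functions.}
Write a smooth real $F$ as $F_0+2\operatorname{Im}G$, with
$G=i\sum_{k\ge1}F_{-k}z^{-k}$. The constant $F_0$ affects neither side
of Eq.~\eqref{limit}. The Taylor polynomials of $e^G$ in $1/z$ converge
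in $C^1$ on $|z|\ge1$. They eventually have no zeros there, and so have
the form $\prod_i(1-x_i/z)$ with $|x_i|<1$. Perturbing the zeros and the
poles shows that the functions already treated approximate $F-F_0$ in
$C^1$.

The left side of Eq.~\eqref{limit} is equicontinuous in $F\in C^1$ by
Eq.~\eqref{equi}. The squared Hilbert--Schmidt norm of $P_+fP_-$ is
$\sum_{k\ge1}k|f_k|^2$. Thus $F\mapsto K_F$ is continuous from $C^1$ to
the trace class, and the right side is continuous too.
\end{proof}

For $n=1$, Eq.~\eqref{finite} gives $M=|x-y|^2/|1-\bar xy|^2$. Letting
$y\to0$ proves Eq.~\eqref{twopoint}.

\section{Comparison with an arbitrary core}

For a critical symbol $a$ and $0<s=\xi/2\pi<1$, put
\[
 \delta_a(\xi)=\frac{4\pi^2}{a(\xi)}-\frac{\pi}{\sin\pi s},\qquad
 a^\vee=\frac{a_{1/2}^2}{a}.
\]
By Eq.~\eqref{critical}, $\delta_a$ is bounded and $a^\vee$ is critical.
Note that $a_\mu^\vee=a_{1-\mu}$.

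\begin{proposition}[Enclosure]\label{enclosure}
For every critical $a$ there are $0<\mu_-\le\mu_+<1$ with
$a_{\mu_+}\le a\le a_{\mu_-}$.
\end{proposition}
\begin{proof}
Both $f_s(x)$ and $f_s(1-x)$ solve
$x(1-x)f''+(1-2x)f'-s(1-s)f=0$, so their Wronskian is a multiple of
$1/[x(1-x)]$. The multiple is fixed by
$f_s(1-x)\sim\pi^{-1}\sin(\pi s)\log(1/x)$ as $x\downarrow0$. This gives
\[
 \frac{d}{dx}\frac{f_s(1-x)}{f_s(x)}=-\frac{\sin\pi s}{\pi x(1-x)f_s(x)^2}.
\]
Integrating from $x=1/2$,
\begin{equation}\label{wronskian}
 \delta_{a_\mu}(\xi)=\int_{1-\mu}^{1/2}\frac{dx}{x(1-x)f_s(x)^2}.
\end{equation}
In particular $a_\mu$ decreases with $\mu$. Termwise comparison of the
series shows, for $x\le1/2$, that
$1\le f_s(x)^2\le f_{1/2}(1/2)^2=1.393\ldots<7/5$. Hence
\begin{equation}\label{delta}
 \frac57\log\frac{\mu}{1-\mu}\le\delta_{a_\mu}\le\log\frac{\mu}{1-\mu},
 \qquad\mu\ge\frac12 .
\end{equation}
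For $\mu_+$ close enough to one we get $\delta_{a_{\mu_+}}\ge\delta_a$,
that is, $a_{\mu_+}\le a$. The same argument gives $a_\nu\le a^\vee$ for
some $\nu<1$. Then $a\le a_{1-\nu}$.
\end{proof}

The three quantitative statements in the Letter follow from these
formulas and Ginibre monotonicity.

First, Eq.~\eqref{wronskian} bounds $\partial_\mu\delta_{a_\mu}$ below,
uniformly in $s$ and locally uniformly in $\mu$. This gives
$\mu_\pm=\mu+O(\varepsilon)$ for small perturbations of $1/a_\mu$.

Second, the pure chain has $a=4\pi^2\sigma$, where $\sigma=s(1-s)$. The
partial fractions of $\pi/\sin\pi s$ give
\[
 \delta_a=\sum_{n\ge1}(-1)^{n-1}\frac{2n+1}{n(n+1)+\sigma}.
\]
The derivative in $\sigma$ is negative, being an alternating series with
decreasing terms and a negative first term. Thus
$4-\pi\le\delta_a\le1$. By Eq.~\eqref{delta} it suffices that
$\log[\mu_-/(1-\mu_-)]\le4-\pi$ and $\log[\mu_+/(1-\mu_+)]\ge7/5$. The
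values $0.70$ and $0.81$ satisfy these conditions.

Third, increasing $J_1$ by $J$ adds $2J$ to $\delta_{a^\vee}$. Applying
Eq.~\eqref{delta} to $a^\vee$ shows that both $\log(1/\mu_\pm)$ can be
taken of order $J$ for large $J$.

\section{Cosine potentials and the junction}

\subsection*{Replacing a one-site weight by a Gaussian}

Call $w:\Z\to[0,1]$ \emph{admissible} if it is even, $w(0)=1$,
$w(1)>0$, and
\[
 k_w(u,v)=w\Bigl(\frac{u+v}2\Bigr)w\Bigl(\frac{u-v}2\Bigr)
\]
is a positive semidefinite kernel on $\Z$. Here $k_w=0$ when $u+v$ is
odd. The kernel of the Gaussian weight $w_t(n)=e^{-tn^2}$ is positive
semidefinite, since it has rank one on each parity class.

\begin{lemma}[Gaussian minorant]\label{minorant}
For each admissible $w$ there is $t>0$ with the following property. Let
$\mathcal C$ be a positive definite form on neutral vectors, and give
neutral $q\in\Z^N$ the weight $e^{-\mathcal C(q)}\prod_jw(q_j)$. For
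every real linear $\ell$, replacing $w$ by $w_t$ does not increase
$\E\cosh\ell(q)$ and does not decrease $\E\cos\ell(q)$.
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality for $k_w$ gives
\begin{equation}\label{CS}
 w(n)^2w(p)^2\le w(n+p)\,w(n-p).
\end{equation}
Taking $p=1$ and inducting gives $w(n)\ge e^{-cn^2}$, where
$c=-\log w(1)$.

With $n=(u+v)/2$ and $p=(u-v)/2$, define
$D(u,v)=w(n)w_t(p)-w_t(n)w(p)$, and put $D=0$ when $u+v$ is odd. We
claim that $D$ is positive semidefinite for large $t$. It is symmetric
and odd in each variable, so it suffices to consider $u,v\ge1$. On the
diagonal, $D(u,u)=w(u)-w_t(u)\ge w(u)/2$ for large $t$. If $u>v\ge1$,
then $n>p\ge1$. Equation~\eqref{CS} and the lower bound on $w$ give
\[
 w(n)w_t(p)\le\sqrt{w(u)w(v)}\,e^{-(t-c)p^2},\qquad
 w_t(n)w(p)\le e^{-tn^2}\le\sqrt{w(u)w(v)}\,e^{-(t-2c)n^2}.
\]
Thus $|D(u,v)|\le\sqrt{w(u)w(v)}\,e^{-(t-2c)p^2}$ for $t>2c$. After
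division by $\sqrt{w(u)w(v)}$, the kernel is diagonally dominant once
$2\sum_{p\ge1}e^{-(t-2c)p^2}\le1/2$. This proves the claim.

Now replace the weights one site at a time. Let $\E$ and $\E'$ differ
only at site $j$, where they use $w$ and $w_t$. Introduce two copies and
put $u=q+q'$ and $v=q-q'$. Then $\E O-\E'O$ is a positive multiple of
\[
 \sum_{u,v\ \rm neutral}[O(q)-O(q')]\,D(u_j,v_j)\prod_{i\ne j}k_i(u_i,v_i)\,
 e^{-\mathcal C(u)/2}e^{-\mathcal C(v)/2},
\]
where each $k_i$ is $k_w$ or $k_{w_t}$. For $O=\cosh\ell$, the bracket
is $2\sinh(\ell(u)/2)\sinh(\ell(v)/2)$. For $O=-\cos\ell$, it is
$2\sin(\ell(u)/2)\sin(\ell(v)/2)$. By the Schur product theorem the
summand is a positive semidefinite kernel. The sum is therefore
nonnegative.
\end{proof}

\begin{lemma}[Two admissible weights]\label{admissible}
Let $E_J>0$.
\begin{enumerate}
\item[(i)] The weight $w(n)=\exp(-E_J\mathbf1_{n\ne0})$ is admissible.
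\item[(ii)] Let $\zeta$ be a continuous centered Gaussian process on
$[0,1]$, possibly zero, and put
\begin{equation}\label{Q}
 Q(x)=\E\exp\Bigl(E_J\int_0^1\cos2\pi[x+\zeta(s)]\,ds\Bigr).
\end{equation}
Its normalized Fourier coefficients $w(n)=\hat Q(n)/\hat Q(0)$ are
admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $k_w$ is a positive multiple of
$\mathbf1_{u\equiv v\bmod2}\exp[E_J(\mathbf1_{u=v}+\mathbf1_{u=-v})]$.
The exponent is a positive semidefinite kernel, and hence so is $k_w$.

In (ii), expand the exponential. Gaussian characteristic functions are
positive, so $\hat Q(n)>0$ for every $n$. The function $Q$ is even and
positive, so $w$ is even and at most one. The double Fourier
coefficients of $Q(x+x')Q(x-x')$ are $\hat Q(0)^2k_w(u,v)$. Write two
independent copies of $\zeta$ as $\zeta_+\pm\zeta_-$, with $\zeta_\pm$
independent and identically distributed. Then
\[
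 Q(x+x')Q(x-x')=\E\exp\Bigl(2E_J\int_0^1\cos2\pi[x+\zeta_+(s)]\cos2\pi[x'+\zeta_-(s)]\,ds\Bigr).
\]
Expansion gives a positive mixture of products $\phi(x)\phi(x')$, with
$\phi$ real and even. Taking Fourier coefficients proves the claim.
\end{proof}

\subsection*{Two-sided comparison}

Write $\E_\mu$ for the integer chain with symbol $a_\mu$, and $|g|$ for
the Euclidean norm.

\begin{theorem}[Comparison with the solvable line]\label{comparison}
Fix any of the three critical models. There are $0<\mu_-\le\mu_+<1$,
$t\ge0$, and a Fourier multiplier $L$ with $0\le L\le1$ and
$L(\xi)=1+O(|\xi|)$, all independent of $N$, such that every neutral
$g\in\R^N$ satisfies
\begin{equation}\label{twosided}
 e^{-t|g|^2}\,\E_{\mu_+}\cos2\pi\langle Lg,h\rangle
 \le\E\cos2\pi\langle g,h\rangle
 \le\E_{\mu_-}\cos2\pi\langle g,h\rangle .
\end{equation}
\end{theorem}
\begin{proof}
\emph{Integer chains.}
Proposition~\ref{enclosure} and Ginibre monotonicity give
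Eq.~\eqref{twosided} with $t=0$ and $L=1$.

\emph{Cosine chains.}
The upper bound follows by sending $E_J\to\infty$, which gives the
integer chain. We prove the lower bound more generally, for a real chain
with critical symbol $a$ and any one-site weight $Q$ of the form
\eqref{Q}. The cosine chain is the case $\zeta=0$.

Put $\mathcal C(q)=2\pi^2\langle q,A^{-1}q\rangle$ on neutral vectors,
and write $\mathcal C(q,g)$ for its polarization. Expand each $Q(h_j)$
in a Fourier series. The uniform shift imposes neutrality, so
\begin{equation}\label{charges}
 \E\cos2\pi\langle g,h\rangle
 =\frac{\sum_q e^{-\mathcal C(q-g)}\prod_jw(q_j)}{\sum_q e^{-\mathcal C(q)}\prod_jw(q_j)},
\end{equation}
with both sums over neutral integer vectors. By Poisson summation, the
integer chain obeys the same formula with $w=1$. In particular all these
expectations are positive.

The right side of Eq.~\eqref{charges} is $e^{-\mathcal C(g)}$ times the
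mean of $\cosh2\mathcal C(q,g)$. By Lemmas~\ref{minorant} and
\ref{admissible}, it does not increase when $w$ is replaced by $w_t$.
Define a critical symbol $a'$ by $1/a'=1/a+t/2\pi^2$, and let $L=a'/a$.
The corresponding form is $\mathcal C'(q)=\mathcal C(q)+t|q|^2$.
Completing the square in each Fourier mode gives
\[
 \mathcal C(q-g)+t|q|^2=\mathcal C'(q-Lg)+t\langle g,Lg\rangle .
\]
Thus Eq.~\eqref{charges} is at least $e^{-t|g|^2}$ times the expectation
of $\cos2\pi\langle Lg,h\rangle$ in the integer chain with symbol $a'$.
Apply the first case to $a'$.

\emph{The junction: upper bound.}
Write $b(\xi)=2\pi|\xi|+m\xi^2$. Ginibre monotonicity applies to the
junction after its time integral is replaced by Riemann sums. Bounded
convergence then removes this approximation.

Restrict the quadratic action to functions that are linear on each unit
interval. This decreases the Gaussian covariance. Next impose
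$h_j\in\Z$. Both operations increase $\E\cos2\pi\langle g,h\rangle$. The
restricted quadratic action has the critical symbol
\[
 a^\sharp(\xi)=\sum_{n\in\Z}b(\xi+2\pi n)
 \left(\frac{\sin(\xi/2)}{\xi/2+\pi n}\right)^4 .
\]
For integer heights, $\int_0^1\cos2\pi(h_j+sd_j)\,ds=\mathbf1_{d_j=0}$.
The increments $d$ form an arbitrary neutral integer vector, and they
carry the weight of Lemma~\ref{admissible}(i). By Lemma~\ref{minorant},
replacing that weight by a suitable $e^{-t'd_j^2}$ increases the
expectation once more. The result is the integer chain with critical
symbol $a^\sharp+8t'\sin^2(\xi/2)$. Apply the first case.

\emph{The junction: lower bound.}
Let $G$ be the Gaussian field defined by the quadratic part of
Eq.~\eqref{junction}. For a neutral, finitely supported signed measure
$q$ on $\R/N\Z$, put $\bar q_j=q([j,j+1))$ and
$\varrho(j+s)=q((j+s,j+1))$ for $0\le s<1$. Then
\[
 \int G\,dq=\sum_j\bar q_jG(j)+\int\varrho\,dG .
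\]
The last term has variance at most $\|\varrho\|_2^2/m$. Its covariance
with the sum is bounded in absolute value by
\[
 \frac1N\sum_{k\ne0}\frac{|\xi_k|}{b(\xi_k)}
 \Bigl|\sum_j\bar q_je^{i\xi_kj}\Bigr|\,\Bigl|\int\varrho(s)e^{i\xi_ks}ds\Bigr|
 \le C|\bar q|\,\|\varrho\|_2 .
\]
Here we used $|\xi|/b(\xi)\le C/(1+|\xi|)$, the Cauchy--Schwarz
inequality and Parseval's identity. For a sufficiently large constant
$\kappa$, therefore,
\[
 \Var\int G\,dq\le\Var\sum_j\bar q_jG(j)+\kappa^2\bigl(|\bar q|^2+\|\varrho\|_2^2\bigr).
\]
The right side is the variance of $\int G'dq$ for the field
\[
 G'(j+s)=G(j)+\kappa\eta_j+\kappa\beta_j(s),\qquad0\le s<1 .
\]
The $\eta_j$ are standard normal variables and the $\beta_j$ are
standard Brownian motions, independent of each other and of $G$.
Replacing $G$ by $G'$ thus decreases $\E\cos2\pi\langle g,h\rangle$.

Integrate out the Brownian motions. The values $h_j=G'(j)$ form a real
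chain with the one-site weight \eqref{Q}, where $\zeta=\kappa\beta_0$.
Its symbol $a^\flat$ is given by
\[
 \frac1{a^\flat(\xi)}=\kappa^2+\sum_{n\in\Z}\frac1{b(\xi+2\pi n)}
\]
and is critical. The second case supplies the lower bound.

Finally, decreasing $\mu_-$ or increasing $\mu_+$ preserves
Eq.~\eqref{twosided}, so we may assume $\mu_-\le\mu_+$.
\end{proof}

\begin{theorem}[Critical bounds]
Equations~\eqref{bounds}--\eqref{rough} hold for all three models. No
subsequential limit of the field $X_N$ is Gaussian.
\end{theorem}
\begin{proof}
Expanding Eq.~\eqref{twosided} to second order in $g$ gives
\[
 \E_{\mu_-}\langle g,h\rangle^2\le\E\langle g,h\rangle^2
 \le\E_{\mu_+}\langle Lg,h\rangle^2+\frac{t}{2\pi^2}|g|^2 .
\]
Apply this to the real and imaginary parts of $\hat h_k$ and use
Eq.~\eqref{mobility}. This proves Eq.~\eqref{bounds}. The first bound in
Eq.~\eqref{equi} then holds for every model, so subsequential limits
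exist. Equation~\eqref{rough} follows from
\[
 \E(h_r-h_0)^2=\frac1N\sum_{k\not\equiv0}\frac{1-\cos r\xi_k}{\pi|\xi_k|}\,\mu_N(\xi_k),
 \qquad
 \sum_{k=1}^{\lfloor N/2\rfloor}\frac{1-\cos r\xi_k}{k}=\log r+O(1),
\]
where the first sum takes $\xi_k\in(-\pi,\pi]$.

Next write $X_N(F)=2\pi\langle g,h\rangle$. The vector $g$ is neutral
and $|g|^2=O(1/N)$. By Eq.~\eqref{modes} and $1-L=O(|\xi|)$,
\[
 \E_{\mu_+}\langle(1-L)g,h\rangle^2\le C|g|^2\longrightarrow0 .
\]
Equation~\eqref{twosided} and Theorem~\ref{scaling} now give
Eq.~\eqref{sandwich}.

Suppose a limit were Gaussian. It is centered, by symmetry. As
$\varepsilon\to0$,
\[
 \det(1-\mu K_{\varepsilon F})=1-\mu\varepsilon^2\sum_{k\ge1}k|F_k|^2+o(\varepsilon^2).
\]
The upper bound in Eq.~\eqref{sandwich} would then force
$\Phi(F)\le\exp(-\mu_-\sum_{k\ge1}k|F_k|^2)$. For $F=F_x$ this reads
$\Phi(F_x)\le(1-|x|^2)^{\mu_-}$. The lower bound and
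Eq.~\eqref{twopoint} give $\Phi(F_x)\ge1-\mu_+>0$. These are
incompatible as $|x|\to1$.
\end{proof}

Sampling the junction at integer times does not affect these
conclusions. Translation invariance in time gives
$\E|\hat h_k|^2=\sum_{n\in\Z}\E|\tilde h_{k+nN}|^2$. Comparison with
$E_J=0$ bounds the terms with $n\ne0$ by $C/N$ in total, for
$|\xi_k|\le\pi$. Thus Eq.~\eqref{bounds} also holds with $\tilde h_k$ in
place of $\hat h_k$.

\end{document}
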